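\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[english]{babel}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mob}{mob}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Size of discriminants in $\SL(n,\Z)$]{Size of discriminants of random matrices in $\SL(n,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be a random element of a large ball in $\SL(n,\Z)$, $n\geq2$. We compare the discriminants of $\Z[\gamma]$, of the multiplier ring $M(n,\Z)\cap\Q[\gamma]$ and of the maximal order of $\Q[\gamma]$, and prove that the joint law of their ratios converges, with a power saving in total variation. For $n=2$, convergence is a theorem of Maucourant. In every dimension, $\Z[\gamma]$ is a ring of integers with positive probability, about 58\% for $n=3$. The main step is a squarefree sieve for discriminants of monic polynomials with constant term $(-1)^n$.
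\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random matrices}

Fix $n\geq2$, and put $\Gamma=\SL(n,\Z)$ and $N=n(n-1)/2$. Let $\PP_T$ be the uniform probability on the ball
$$\Gamma_T=\{\gamma\in\Gamma\,:\,\|\gamma\|\leq T\}$$
for the Frobenius norm. This ball has $\asymp T^{2N}$ elements, see \cite[(1.2)]{NS}. Write $\chi_\gamma=\det(xI_n-\gamma)$, and let $\Delta=\Delta(\gamma)$ be the discriminant of $\chi_\gamma$.

If $\Delta\neq0$, the algebra $\K=\Q[\gamma]$ is a product of number fields, and with probability tending to $1$ it is a field. It contains three orders
$$\Z[\gamma]\ \subset\ \OO_\gamma=\Q[\gamma]\cap M(n,\Z)\ \subset\ \OO_\K,$$
with discriminants $\Delta$, $\Delta_\gamma$ and $\Delta_\K$. We ask how far apart they usually are.

\subsection{Discriminants}

As in \cite{Mau}, set $u_\gamma=[\OO_\gamma:\Z[\gamma]]$ and $f_\gamma=[\OO_\K:\OO_\gamma]$, so that
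$$\Delta=u_\gamma^2\Delta_\gamma,\qquad \Delta_\gamma=f_\gamma^2\Delta_\K.$$
For $n=2$, Maucourant \cite[Theorem 2]{Mau} proved that the law of $(u_\gamma,f_\gamma)$ has a limit. He controls large square factors of $\Delta$ through the factorization $\Delta=(\Tr\gamma-2)(\Tr\gamma+2)$, which bounds the primes involved by $O(T^{1/2})$. For $n\geq3$ there is no such factorization, and primes as large as $T^N$ have to be considered. Our main result covers every $n$ and gives a rate.

\begin{thm}\label{main}
For every $n\geq2$, there are $\delta>0$ and a probability $(q_{a,b})_{a,b\geq1}$ such that
$$\sum_{a,b\geq1}\big|\PP_T(u_\gamma=a,\ f_\gamma=b)-q_{a,b}\big|=O(T^{-\delta}).$$
\end{thm}

The limit is an Euler product. The two indexes are defined in the same way for $\gamma\in\SL(n,\Z_p)$ with $\Delta\neq0$. Let $E_{p,i,j}$ be the set where they equal $p^i$ and $p^j$, and let $\mu_p$ be the Haar probability. Then
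\begin{equation}\label{qab}
q_{a,b}=\prod_p\mu_p(E_{p,v_p(a),v_p(b)}).
\end{equation}

\begin{cor}\label{maximal}
The probability that $\Z[\gamma]$ is the ring of integers of a number field of degree $n$ is $q_{1,1}+O(T^{-\delta})$ for some $\delta>0$, where
$$q_{1,1}=\prod_p\Bigg(\frac{p-1}{p^n}\sum_{\bar P}\ \prod_{\phi\,\|\,\bar P}\frac1{1-p^{-\deg\phi}}\Bigg)>0.$$
Here $\bar P\in\F_p[x]$ runs over the monic polynomials of degree $n$ with constant term $(-1)^n$, and $\phi$ over the monic irreducible factors of $\bar P$ of multiplicity one.
\end{cor}

For $n=2$ this is the constant $0.3267\ldots$ of \cite{Mau}. For $n=3$ its numerical value is about $0.58$. In particular, $\Delta_\gamma=\Delta_\K$ has positive limiting probability for every $n$.

\begin{cor}\label{squarefree}
For some $\delta>0$,
$$\PP_T(\Delta\text{ is squarefree})=\prod_p\mu_p(p^2\nmid\Delta)+O(T^{-\delta}),$$
and the product is positive.
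\end{cor}

For $n=2$, related problems were treated by Hashimoto \cite{Has} for geodesics ordered by length, by Bourgain and Kontorovich \cite{BK} in thin semigroups, and by Shparlinski and Xiao \cite{SX} for squarefree values of $\|\gamma\|^2$. On symmetric varieties, Browning and Gorodnik \cite{BrG} count $r$-free values of polynomials when $r$ is large enough. For random monic polynomials, the analogues of the two corollaries are due to Bhargava, Shankar and Wang \cite{BSW}. We know of no earlier result of this kind for random matrices of size $n\geq3$; see the discussion in \cite[\S4]{Mar}, and \cite{LV} for conjectures on symmetric matrices.

\subsection{Class numbers}

Let $h_\K$ and $R_\K$ be the class number and the regulator of $\K$.

\begin{cor}\label{class}
In probability, as $T\to+\infty$,
$$\frac{\log|\Delta_\K|}{\log T}\to n(n-1),\qquad \frac{\log(h_\K R_\K)}{\log T}\to\frac{n(n-1)}2.$$
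\end{cor}

\subsection{Large square factors}

Let $\mathcal P_T$ be the set of integer polynomials
\begin{equation}\label{poly}
P=x^n+a_1x^{n-1}+\dots+a_{n-1}x+(-1)^n
\end{equation}
whose complex roots have modulus at most $T$. It contains $\chi_\gamma$ for all $\gamma\in\Gamma_T$. It lies in the box $|a_i|\leq2^nT^i$, which has $O(T^N)$ integer points. We call a family of subsets of $\mathcal P_T$ \emph{sparse} if their cardinality is $O(T^{N-\delta})$ for some $\delta>0$. Most of the paper is spent on the following estimate.

\begin{thm}\label{tail}
For every $\alpha>0$, the set of $P\in\mathcal P_T$ such that $p^2\mid\Delta(P)$ for some prime $p>T^\alpha$ is sparse.
\end{thm}

When the constant term also varies, this is contained in the tail estimate of \cite{BSW}. That estimate saves a factor $T^{1/5}$, while fixing the constant term costs $T^n$, so it does not imply Theorem \ref{tail}.

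\subsection{Concluding remarks}

The framework for Theorem \ref{tail} is that of \cite{BSW}, which builds on Bhargava and Gross \cite{BG}. One lifts $P$ to a pair of symmetric matrices lying in a distinguished orbit, sieves in the main body of a fundamental domain, and counts in the cusp. In our case both matrices are unimodular, so the counting takes place on a hypersurface. This requires a bound for unimodular symmetric matrices in skew boxes, a different analysis of the cusp, and a reduction of the main body to a sieve on $\Gamma$.

To return to matrices, one would like to know that at most $T^{N+\epsilon}$ elements of $\Gamma_T$ share a characteristic polynomial. Uniform bounds of this type are studied in \cite{BGS,Hab}. We do not need them: a nearly sharp bound becomes elementary once a small set of matrices is removed.

We do not optimize $\delta$, and for $n\geq3$ we do not decide whether all the $q_{a,b}$ are positive. For $n=2$, the rate needs little beyond the argument of \cite{Mau}.

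\subsection{Plan of the paper}

Section \ref{tools} collects standard tools. Section \ref{proofmain} deduces Theorem \ref{main} from three facts, following the scheme of \cite{Mau}. The first two are proved in Sections \ref{reduction} and \ref{local}. Section \ref{transfer} derives the third from Theorem \ref{tail}, whose proof occupies Sections \ref{large} and \ref{cusp}. The corollaries are proved in Section \ref{corollaries}, and symmetric matrices are counted in Appendix \ref{app}.

Throughout, $T$ is large and $p,\ell$ are primes. Implied constants may depend on $n$ and on the parameters $\alpha,\eta,\epsilon$. We write $[k]=\{1,\dots,k\}$. The submatrix of $B$ with rows $I$ and columns $J$ is $B_{I,J}$, and $B_k=B_{[k],[k]}$.

\section{Equidistribution and sieves}\label{tools}

Let $\mu=\otimes_p\mu_p$ be the Haar probability of $\SL(n,\hat\Z)$. Summing the estimate of Nevo and Sarnak over cosets gives the following.

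\begin{thm}[{\cite[Theorem 3.2]{NS}}]\label{equid}
There is $\beta>0$ such that, uniformly in $q\geq1$ and $\Omega\subset\SL(n,\Z/q\Z)$,
$$\PP_T(\gamma\bmod q\in\Omega)=\mu(\gamma\bmod q\in\Omega)+O(q^{n^2}T^{-\beta}).$$
\end{thm}

\begin{lem}\label{groupsieve}
There is $\beta_1>0$, depending only on $n$, with the following property. If $\Omega_\ell\subset\SL(n,\F_\ell)$ has density at least $c>0$ for each $\ell>\ell_0$, then
$$\PP_T(\gamma\bmod\ell\notin\Omega_\ell\text{ for all }\ell_0<\ell\leq T)=O_{c,\ell_0}(T^{-\beta_1}).$$
\end{lem}
\begin{proof}
We use Tur\'an's second moment argument. Put $Q=T^{2\beta_1}$, and let $X$ count the $\ell\in(\ell_0,Q]$ with $\gamma\bmod\ell\in\Omega_\ell$. Under $\mu$, this is a sum of independent indicators, with mean $m\gg Q/\log Q$. By Theorem \ref{equid}, the $\PP_T$-mean of $(X-m)^2$ is at most $m+O(Q^{2n^2+2}T^{-\beta})$. For $\beta_1$ small, it follows that $\PP_T(X=0)\ll1/m$.
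\end{proof}

We also need the large sieve, in a weak form.

\begin{lem}[{\cite[\S12.1]{Serre}}]\label{largesieve}
Let $\mathcal L$ be a nonempty set of primes $\leq\sqrt S$. Suppose that a subset of $\Z^k$ lies in a cube of side $S$ and misses at least $c\ell^k$ classes modulo each $\ell\in\mathcal L$, where $c>0$. Then it has $O_{c,k}(S^k/|\mathcal L|)$ elements.
\end{lem}

\begin{lem}\label{sublevel}
Let $F\in\Z[x_1,\dots,x_k]$ be nonzero. There is $c>0$ such that the set $\{|F|\leq t\}$ has measure $O_F(t^c)$ in $[-1,1]^k$. The same holds for $\{|F|_p\leq t\}$ in $\Z_p^k$, uniformly in $p$.
\end{lem}
\begin{proof}
We may assume that $F$ has degree $d\geq1$ in $x_k$. On this set, either the leading coefficient has absolute value at most $t^{1/2}$, or $x_k$ is within $t^{1/(2d)}$ of one of the $d$ roots. The lemma follows by induction on $k$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

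\subsection{The three facts}

Let $d_\gamma$ be the largest integer whose square divides $\Delta$, with $d_\gamma=\infty$ if $\Delta=0$. For $\gamma\in\SL(n,\hat\Z)$ we define $u_\gamma,f_\gamma,d_\gamma$ as the products of their local versions. On $\Gamma$ this agrees with the earlier definitions. We shall prove:
\begin{enumerate}
\item If $d_\gamma=d<\infty$, then $(u_\gamma,f_\gamma)$ depends only on $d$ and on $\gamma\bmod d^n$.
\item For some $\kappa>0$, the series $\sum_{d\geq1}d^\kappa\mu(d^2\mid\Delta)$ converges.
\item For each $\alpha>0$, there is $\delta>0$ such that
$$\PP_T(\Delta\neq0,\ p^2\mid\Delta\text{ for some }p>T^\alpha)=O(T^{-\delta}).$$
\end{enumerate}

\subsection{Proof of the theorem}

By the second fact, $d_\gamma$ is finite $\mu$-almost surely. Hence $q_{a,b}=\mu(u_\gamma=a,f_\gamma=b)$ is a probability, and it satisfies (\ref{qab}). It is enough to show that, uniformly in $S\subset\N^3$,
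\begin{equation}\label{TV}
\PP_T\big((u_\gamma,f_\gamma,d_\gamma)\in S\big)=\mu\big((u_\gamma,f_\gamma,d_\gamma)\in S\big)+O(T^{-\delta}).
\end{equation}

Put $D=T^\alpha$, with $\alpha$ small. If $d_\gamma>D$, then either the event of the third fact occurs, or $k^2\mid\Delta$ for some $D<k\leq D^2$. By Theorem \ref{equid} and the second fact, the latter event has probability $O(D^{-\kappa}+D^{4n^2+2}T^{-\beta})$. It contains $\{\Delta=0\}$. So there is $\delta_0>0$, and for each small $\alpha$ there is $\delta(\alpha)>0$, with
\begin{equation}\label{tight}
\PP_T(\Delta=0)\ll T^{-\delta_0},\qquad\PP_T(d_\gamma>D)\ll T^{-\delta(\alpha)}.
\end{equation}

Let $\mathbf1_S$ be the indicator of the event in (\ref{TV}). By the first fact, it agrees on $\{d_\gamma=d\}$ with the indicator $\psi_d$ of a set of classes modulo $d^n$. Writing $\mob$ for the M\"obius function, we have, when $d_\gamma<\infty$,
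$$\mathbf1_S=\sum_{d,e\geq1}\mob(e)\,\psi_d\,\mathbf1_{(de)^2\mid\Delta}.$$
Let $\Psi$ be the part of this sum with $de\leq D$. The second fact and the divisor bound give $\int|\Psi-\mathbf1_S|\,d\mu\ll D^{-\kappa/2}$. By Theorem \ref{equid}, the means of $\Psi$ under $\PP_T$ and $\mu$ differ by $O(D^{2+(n+2)n^2}T^{-\beta})$.

On $\Gamma_T$, we have $\Psi=\mathbf1_S$ if $d_\gamma\leq D$. Moreover $|\Psi|\ll T^\epsilon$ if $\Delta\neq0$, and $|\Psi|\leq D^2$ always. By (\ref{tight}), the $\PP_T$-mean of $|\Psi-\mathbf1_S|$ is $O(T^{\epsilon-\delta(\alpha)}+T^{2\alpha-\delta_0})$. Choosing $\alpha$ and then $\epsilon$ small proves (\ref{TV}). \qed

\section{The indexes and the discriminant through reduction}\label{reduction}

\subsection{The first fact}

Suppose $d_\gamma=d$. Then $u_\gamma f_\gamma$ divides $d$, so $\OO_\K\subset\frac1d\Z[\gamma]$. The classes of $\frac1d\Z[\gamma]$ modulo $\Z[\gamma]$ are represented by the matrices $Q(\gamma)/d$, where $Q$ has degree $<n$ and integer coefficients in $[0,d)$. Such a matrix is in $\OO_\gamma$ if and only if $Q(\gamma)\equiv0\bmod d$. It is in $\OO_\K$ if and only if $d^i$ divides the coefficient of $x^{n-i}$ in $\chi_{Q(\gamma)}$ for all $i$. Both conditions depend only on $\gamma\bmod d^n$. The same description holds over $\hat\Z$, which proves the first fact.

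\subsection{Square factors of the discriminant}

The discriminant of (\ref{poly}) has degree $n$ in $a_{n-1}$, with leading coefficient $\pm(n-1)^{n-1}$. Let $W\in\Z[a_1,\dots,a_{n-2}]$ be the resultant of $\Delta$ and $\partial\Delta/\partial a_{n-1}$ in this variable. It is nonzero, because for $a_1=\dots=a_{n-2}=0$ the polynomial $\Delta=\pm(n-1)^{n-1}a_{n-1}^n\pm n^n$ has simple roots. The next lemma is the distinction between strong and weak divisibility used in \cite{BSW}.

\begin{lem}\label{dichotomy}
Let $p>n$, and let $P$ be of the form (\ref{poly}) over $\Z_p$, with $p^2\mid\Delta(P)$. Then one of the following holds.
\begin{itemize}
\item[(S)] $p\mid W(a_1,\dots,a_{n-2})$, and $a_{n-1}$ lies in one of at most $n$ classes modulo $p$.
\item[(W)] There is $r\in\Z$ with $p^2\mid P(r)$ and $p\mid P'(r)$, and $a_{n-1}$ lies in one of at most $n$ classes modulo $p^2$.
\end{itemize}
These classes depend only on $p,a_1,\dots,a_{n-2}$.
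\end{lem}
\begin{proof}
If $\gcd(P,P')$ has degree at least $2$ modulo $p$, the Sylvester matrix has corank at least $2$ modulo $p$. Then $p$ divides $\Delta$ and its partial derivatives, and (S) holds.

Otherwise $P\bmod p$ has one double root $r\in[0,p)$, and its other roots are simple. By Hensel's lemma, $P$ has a factor $(x-r)^2+b(x-r)+c$ with $p\mid b,c$, and $\Delta$ is a unit times $b^2-4c$. So $p^2\mid P(r)$. Modulo $p$, the number $r$ is a root of $xP'-P$, which has constant term $\pm1$ and does not involve $a_{n-1}$. This leaves at most $n$ values of $r$, all nonzero. Each of them determines $a_{n-1}$ modulo $p^2$.
\end{proof}

\section{The local factors}\label{local}

Call $\gamma\in\SL(n,\Z_p)$ \emph{cyclic} if its reduction is conjugate under $\GL(n,\F_p)$ to a companion matrix.

\begin{lem}\label{density}
The map $\gamma\mapsto\chi_\gamma$ sends the restriction of $\mu_p$ to cyclic matrices to the measure on $\Z_p^{n-1}$ with density
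$$\frac{p-1}p\prod_{\phi\mid\bar P}(1-p^{-\deg\phi})^{-1}\leq2^n,$$
where $\phi$ runs over the monic irreducible factors of $\bar P=P\bmod p$.
\end{lem}
\begin{proof}
The companion matrix of $\bar P$ has centralizer $(\F_p[x]/\bar P)^\times$. So its conjugacy class has density $(p-1)/|(\F_p[x]/\bar P)^\times|$ in $\SL(n,\F_p)$. Companion matrices form a section of $\gamma\mapsto\chi_\gamma$, so the differential of this map is onto modulo $p$ at each cyclic matrix. By Hensel's lemma, the mass is spread uniformly over the lifts of $\bar P$.
\end{proof}

We now prove the second fact. Non-cyclic matrices have codimension $3$ in $\SL(n)$ by \cite{St}, so their measure is $O(p^{-3})$. By Lemma \ref{dichotomy}, the polynomials with $p^2\mid\Delta$ have measure $O(p^{-2})$. Hence
\begin{equation}\label{psquare}
\mu_p(p^2\mid\Delta)\ll p^{-2}.
\end{equation}
For higher powers, cover $\SL(n,\Z_p)$ by the $n$ sets on which the cofactor of a given entry of the first row is a unit. On each set the other $n^2-1$ entries are coordinates, in which $\mu_p$ has bounded density. Up to a unit, $\Delta$ is a nonzero integer polynomial in these coordinates, independent of $p$. Lemma \ref{sublevel} and (\ref{psquare}) give $c>0$ such that, for $k\geq1$,
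$$\mu_p(p^{2k}\mid\Delta)\ll\min(p^{-2},p^{-ck})\leq p^{-3/2-ck/4}.$$
For $\kappa=c/8$, the series of the second fact is therefore an Euler product with factors $1+O(p^{-3/2})$, and it converges.

\section{From polynomials to matrices}\label{transfer}

The third fact follows from Theorem \ref{tail} and the next proposition.

\begin{prop}\label{pullback}
If $\mathcal S_T\subset\mathcal P_T$ is sparse, then for some $\delta>0$,
$$\PP_T(\Delta\neq0,\ \chi_\gamma\in\mathcal S_T)=O(T^{-\delta}).$$
\end{prop}

For $P$ with $\Delta(P)\neq0$, write $R=\Z[x]/(P)=\Z[\theta]$. By Euler's formula,
\begin{equation}\label{euler}
\langle y,z\rangle=\Tr\big(yz/P'(\theta)\big)
\end{equation}
is the coefficient of $\theta^{n-1}$ in $yz$. This form is unimodular on $R$.

\begin{lem}\label{ideals}
The ring $R$ has $O(|\Delta(P)|^\epsilon X^{1+\epsilon})$ ideals of index at most $X$.
\end{lem}
\begin{proof}
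We use triangular bases, as in \cite{Sz}. Let $I$ be an ideal of finite index, and let $I_i$ be the group of its elements of degree at most $i$ in $\theta$. Choose $\xi_i\in I_i$ with least positive coefficient $c_i$ of $\theta^i$. The index of $I$ is $c_0\cdots c_{n-1}$. Since $\theta\xi_{i-1}\in I_i$, we have $c_i\mid c_{i-1}$ and
$$(c_{i-1}/c_i)\,\xi_i\in\theta\xi_{i-1}+I_{i-1}.$$
Given $I_{i-1}$, which has rank $i$, this leaves at most $(c_{i-1}/c_i)^i$ choices for $I_i$. So at most $c_0\cdots c_{n-1}$ ideals have given $(c_i)$, and at most $(k+1)^np^k$ ideals have index $p^k$.

Thus every Euler factor of $\sum_I[R:I]^{-1-\epsilon}$ is bounded by a constant $C=C(n,\epsilon)$. If $p\nmid\Delta$, then $R$ is maximal at $p$ and the factor is at most $(1-p^{-1-\epsilon})^{-n}$. The sum is therefore at most $\zeta(1+\epsilon)^n\prod_{p\mid\Delta}C\ll|\Delta|^\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pullback}]
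Let $M$ be the matrix formed by the last $n-1$ rows of $\gamma$. Let $\Gamma_T^*$ be the set of $\gamma\in\Gamma_T$ for which these rows span the largest volume among all choices of $n-1$ rows. Every element of $\Gamma_T$ is conjugate to one of $\Gamma_T^*$ by a permutation matrix, so it suffices to count in $\Gamma_T^*$.

For $\gamma\in\Gamma_T^*$, the orthogonal projection of the first row to the row space of $M$ has coordinates in $[-1,1]$ with respect to the rows of $M$. Two first rows completing $M$ in $\Gamma$ differ by an integer combination of the rows of $M$. So $\gamma\mapsto M$ is at most $3^{n-1}$-to-one on $\Gamma_T^*$.

Let $v$ be the first standard column vector, and put
$$k(\gamma)=\det(v,\gamma v,\dots,\gamma^{n-1}v).$$
Changing the first row of $\gamma$ changes $\gamma^iv$ by a combination of $v,\dots,\gamma^{i-1}v$. So $k$ is a polynomial in the $2N$ entries of $M$. It is nonzero and homogeneous of degree $N$. Let $0<\eta<1$. If $|k|\leq T^{N-\eta}$ at an integer point of $[-T,T]^{2N}$, then $|k|\ll T^{N-\eta}$ on the unit cube around it. By Lemma \ref{sublevel}, only $O(T^{2N-c\eta})$ elements of $\Gamma_T^*$ satisfy $|k(\gamma)|\leq T^{N-\eta}$.

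Now fix $P$ with $\Delta(P)\neq0$, and consider the remaining $\gamma$ with $\chi_\gamma=P$. As in the correspondence of Latimer and MacDuffee \cite{LM}, define an isomorphism
$$\varphi_\gamma:R\otimes\Q\to\Q^n,\qquad Q(\theta)\mapsto Q(\gamma)v.$$
The $R$-module $J_\gamma=\varphi_\gamma^{-1}(\Z^n)$ contains $R$ with index $|k(\gamma)|\leq T^N$. Its dual for (\ref{euler}) is an ideal of $R$ of the same index. By Lemma \ref{ideals}, there are $O(T^{N+\epsilon})$ possible $J_\gamma$.

In the basis $(\theta/T)^i$, the matrix of $\varphi_\gamma$ has columns of norm at most $1$, and determinant at least $T^{-\eta}$ in absolute value. So its inverse has entries $O(T^\eta)$. If $J_\gamma=J_{\gamma'}$, then $g=\varphi_{\gamma'}\varphi_\gamma^{-1}$ is an integer matrix with entries $O(T^\eta)$, and $\gamma'=g\gamma g^{-1}$. Each module thus comes from $O(T^{n^2\eta})$ matrices. Altogether,
$$\PP_T(\Delta\neq0,\ \chi_\gamma\in\mathcal S_T)\ll T^{-c\eta}+|\mathcal S_T|\,T^{-N+n^2\eta+\epsilon}.$$
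It remains to take $\eta$ and $\epsilon$ small.
\end{proof}

\section{Large prime factors}\label{large}

This section and the next prove Theorem \ref{tail}. We use a parameter $\eta\in(0,1/10]$, which will be fixed in terms of $n$ in Proposition \ref{body}.

\subsection{Elementary ranges}

Apply Lemma \ref{dichotomy} to a prime $p>T^\alpha$ with $p^2\mid\Delta(P)$. Case (S) is an instance of Ekedahl's sieve \cite{Ek}. There are $O(T^{N-1})$ polynomials with $W=0$. If $W\neq0$, then $a_1,\dots,a_{n-2}$ leave $O(\log T)$ choices for $p$, and each leaves $O(T^{n-1-\alpha}+1)$ choices for $a_{n-1}$. So case (S) is sparse.

In case (W), the primes $p\leq T^{n-1-\eta}$ contribute
$$\ll T^{N-(n-1)}\sum_{T^\alpha<p\leq T^{n-1-\eta}}\Big(\frac{T^{n-1}}{p^2}+1\Big)\ll T^{N-\alpha}+T^{N-\eta}.$$
We are left with the $P\in\mathcal P_T$ for which there are $p$ and $r$ with
\begin{equation}\label{bad}
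p>T^{n-1-\eta},\qquad p^2\mid P(r),\qquad p\mid P'(r).
\end{equation}

\subsection{Generic polynomials}

\begin{lem}\label{generic}
Outside a sparse set, $P\in\mathcal P_T$ is irreducible. If $n\geq4$, then outside a sparse set we also have, with $\K=\Q(\theta)$:
\begin{itemize}
\item[(i)] $\K$ has no quadratic subfield;
\item[(ii)] $c\theta$ is not a square in $\K$ for any $c\in\Q^\times$;
\item[(iii)] $|a^nP(b/a)|$ is not a square for any integers $a,b$ with $0<|a|\leq T^{1/8}$ and $0<|b|\leq T^{9/8}$.
\end{itemize}
\end{lem}
\begin{proof}
We argue as in \cite{Gal}. For large $\ell$, a proportion $\gg1$ of the polynomials (\ref{poly}) over $\F_\ell$ are irreducible. For $n\geq4$, the same is true of those with an irreducible factor of degree $n-1$, and of those with $n$ distinct roots in $\F_\ell$ including a square and a nonsquare. Cut the box of coefficients into cubes of side $T$, and apply Lemma \ref{largesieve}. Outside a sparse set, each of these types occurs modulo some $\ell$.

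The first type gives irreducibility. The second then makes the Galois group doubly transitive, which gives (i). The third gives two embeddings $\K\to\Q_\ell$ sending $\theta$ to different square classes, which gives (ii).

For (iii), fix $a,b,a_1,\dots,a_{n-2}$ and a sign. Then $\pm a^nP(b/a)$ is an affine function of $a_{n-1}$ with slope $\pm a^{n-1}b$. By Lemma \ref{largesieve}, applied with the primes not dividing $2ab$, it is a square for $O(T^{(n-1)/2}\log T)$ values of $a_{n-1}$. So (iii) fails for $O(T^{5/4+N-(n-1)/2}\log T)$ polynomials, a sparse set when $n\geq4$.
\end{proof}

This is enough for small $n$. If $n=2$ and $P$ is irreducible, (\ref{bad}) cannot hold, since $p^2$ would divide $a_1\pm2$. If $n=3$, (\ref{bad}) and Dedekind's criterion give $p\mid[\OO_\K:R]$, so $|\Delta_\K|\ll T^6/p^2\leq T^{2+2\eta}$. By Davenport and Heilbronn \cite{DH}, there are $O(T^{2+2\eta})$ such cubic fields. Each has $O(\log^2T)$ units with all conjugates of modulus at most $T$, because the nonzero vectors of its logarithmic unit lattice have length $\gg1$. The resulting set of polynomials is sparse.

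From now on $n\geq4$. We call $P\in\mathcal P_T$ \emph{bad} if it is irreducible and satisfies (i), (ii), (iii) and (\ref{bad}). For each bad $P$ we fix $p$ and $r$. We must show that the bad polynomials form a sparse set.

\subsection{A unimodular lattice}

Let $P$ be bad, and let $\mathfrak p=(p,\theta-r)$, a prime ideal of $R$ of index $p$. The next lemma is the lift of \cite[\S2.2]{BSW}, written in terms of lattices.

\begin{lem}\label{lift}
There is an $R$-module $L\subset\K$, unimodular for (\ref{euler}), with $L\cap R=\mathfrak p$ and $[L:\mathfrak p]=p$.
\end{lem}
\begin{proof}
Let $\psi\in R$ be the value at $\theta$ of $(P(x)-P(r))/(x-r)$. Since $(\theta-r)\psi=-P(r)$, we have $\langle\psi,Q(\theta)\rangle=Q(r)$ whenever $\deg Q<n$. Choose $t\in\Z$ with $2t\equiv-P'(r)/p\bmod p$, and put
$$\omega=\psi/p+t,\qquad L=\mathfrak p+\Z\omega.$$
Then $\omega\notin R$ and $p\omega\in\mathfrak p$, so $L\cap R=\mathfrak p$ and $[L:\mathfrak p]=p$. Also $(\theta-r)\omega\in\mathfrak p$, so $L$ is an $R$-module. Finally $\langle\omega,\mathfrak p\rangle\subset\Z$, and $\langle\omega,\omega\rangle=P'(r)/p^2+2t/p\in\Z$. Thus $L$ is integral, and it has the same covolume as $R$.
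\end{proof}

Since $\theta$ is a unit of $R$, all the forms $\langle y,z\rangle_\nu=\langle\theta^\nu y,z\rangle$ are unimodular on $L$. For $\nu\in\{0,1\}$, define a Euclidean norm on $\K\otimes\R$ by
$$\|y\|_\nu^2=\sum_{\iota:\K\to\C}\big|\iota\big(\theta^\nu y^2/P'(\theta)\big)\big|.$$
The form $\langle\,,\rangle_\nu$ identifies this Euclidean space isometrically with its dual, and multiplication by $\theta$ has norm at most $T$. To $\nu$ and a basis $(e_i)$ of $L$ we attach the symmetric matrices
$$A=(\langle e_i,e_j\rangle_\nu),\qquad B=(\langle e_i,e_j\rangle_{\nu+1})$$
in $\GL(n,\Z)$. The matrix of $\theta$ is $A^{-1}B$, so the pair $(A,B)$ determines $P$.

\begin{lem}\label{reduced}
For each $\nu\in\{0,1\}$, there are a basis $(e_i)$ of $L$ and numbers $t_1\leq\dots\leq t_n$ in $2^\Z$, with $t_it_{n+1-i}=1$, such that:
\begin{itemize}
\item[(a)] $\|e_i\|_\nu\asymp t_i$, and the $i$-th coordinate of any $y$ is $O(\|y\|_\nu/t_i)$;
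\item[(b)] if $t_k<t_{k+1}$, then $A_{[k],[n-k]}=0$ and $B_{[k],[n-k]}\neq0$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\lambda_i$ be the successive minima of $L$. A Minkowski-reduced basis satisfies (a) with $\lambda_i$ in place of $t_i$. As $L$ is self-dual, Mahler's transference theorem gives $\lambda_i\lambda_{n+1-i}\asymp1$; see \cite[Chapter VIII]{Cas}.

Let $k\leq n/2$. If $A_{[k],[n-k]}\neq0$, then $\lambda_k\lambda_{n-k}\gg1$, so $\lambda_{k+1}\asymp\lambda_k$, and we set $t_{k+1}/t_k=1$. Otherwise we let $t_{k+1}/t_k$ be the largest power of $4$ not exceeding $\lambda_{k+1}/\lambda_k$. Together with $t_it_{n+1-i}=1$, this defines numbers $t_i\asymp\lambda_i$, and the first half of (b) holds.

If both blocks in (b) vanished, the span of $e_1,\dots,e_k$ would be the orthogonal of $e_1,\dots,e_{n-k}$, and would be stable under $\theta$. This contradicts the irreducibility of $P$.
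\end{proof}

Consider also the bases $e_j+\sum_{i<j}c_{ij}e_i$, $1\leq j\leq n$, with integers $0\leq c_{ij}\leq t_j/t_i$. Their $j$-th vector has norm $O(t_j)$. Hence there is $Y=CT$, with $C\geq1$ depending only on $n$, such that in all of them
\begin{equation}\label{box}
|A_{ij}|\ll t_it_j,\qquad|B_{ij}|\leq Yt_it_j.
\end{equation}
We say that $P$ is \emph{in the cusp} if $t_1\leq Y^{-\eta}$ for at least one $\nu\in\{0,1\}$.

\subsection{Outside the cusp}

\begin{prop}\label{body}
If $\eta$ is small enough in terms of $n$, the bad polynomials outside the cusp form a sparse set.
\end{prop}
\begin{proof}
Let $(e_i)$ and $(e_i')$ be the bases of Lemma \ref{reduced} for $\nu=0$ and $\nu=1$, with matrices $(A,B)$ and $(A',B')$. The entries of $A$ and $A'$ are $O(T^{2\eta})$. Write $e_j=\sum_ig_{ij}e_i'$. After changing the sign of $e_1'$ if needed, $g\in\Gamma$. We have
$$B={}^tgA'g,\qquad\|g\|\ll T^{1/2+2\eta},$$
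the bound coming from $\|e_j\|_1\leq T^{1/2}\|e_j\|_0$. So $(A,A',g)$ determines $P$. We fix $A$ and $A'$, which have the same determinant, and sieve $g$.

For odd $\ell$, let $\Omega_\ell$ be the set of $g\in\SL(n,\F_\ell)$ for which $\Theta=A^{-1}\,{}^tgA'g$ has $n$ distinct eigenvalues in $\F_\ell$, and has an eigenvector $w$, with eigenvalue $r_1$ say, such that ${}^twAw\cdot\chi_\Theta'(r_1)$ is a nonsquare.

A matrix $g$ coming from a bad $P$ avoids $\Omega_\ell$ for all $\ell\neq p$. Indeed, $L/\ell L\simeq R/\ell R$, compatibly with $\theta$ and (\ref{euler}). In $R/\ell R$, the eigenline of a simple root $r_1$ is spanned by $w=P(x)/(x-r_1)$. Since $w^2=P'(r_1)w$, we get $\langle w,w\rangle=P'(r_1)$.

We claim that $\Omega_\ell$ has density $\gg1$ for $\ell>\ell_0(n)$, uniformly in $A,A'$. The group $\SL(n,\F_\ell)$ is transitive on symmetric matrices of a given nonzero determinant. So for uniform $g$, the operator $\Theta$ is uniform among the $O(\ell^{N+n-1})$ operators of determinant $1$ that are self-adjoint for $A$. There are $\gg\ell^{n-1}$ tuples of distinct $r_1,\dots,r_n\in\F_\ell$ with product $1$. A nondegenerate form of rank at least $2$ takes each nonzero square class on a proportion $\gg1$ of the lines. Hence there are $\gg\ell^{n-1}\ell^{n-2}\cdots\ell=\ell^N$ ordered orthogonal decompositions into lines, with a prescribed square class on the first line. Each operator arises from at most $n!$ such choices of eigenvalues and eigenlines. This proves the claim.

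By Lemma \ref{groupsieve}, the number of triples $(A,A',g)$ is
$$\ll T^{2\eta n(n+1)}\,T^{(1/2+2\eta)(2N-\beta_1)}=T^{N-\beta_1/2+O(\eta)}.\qedhere$$
\end{proof}

\section{Counting in the cusp}\label{cusp}

The following proposition completes the proof of Theorem \ref{tail}.

\begin{prop}\label{cuspcount}
There are $O(T^{N-\eta/n+\epsilon})$ bad polynomials in the cusp.
\end{prop}

\subsection{A bound for each Bruhat cell}

Let $B$ be an invertible symmetric matrix. By the Bruhat decomposition, there is a unique permutation $\sigma$, the \emph{type} of $B$, such that
$$\rank B_{[i],[j]}=|\{a\leq i:\sigma(a)\leq j\}|\qquad\text{for all }i,j.$$
It is an involution, since $B$ is symmetric. A \emph{pair} will mean $(i,j)$ with $1\leq i\leq j\leq n$. Each pair is of exactly one of three kinds:
\begin{itemize}
\item a \emph{pivot}, if $j=\sigma(i)$;
\item \emph{free}, if $\sigma(i)<j$ or $\sigma(j)<i$;
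\item an element of $Z=\{(i,j):j<\sigma(i)\text{ and }i<\sigma(j)\}$.
\end{itemize}
The next estimate is proved in Appendix \ref{app}.

\begin{prop}\label{cell}
Let $0<X_1\leq\dots\leq X_n$, with $X_n\geq2$. The number of symmetric $B\in\GL(n,\Z)$ of type $\sigma$ with $|B_{ij}|\leq X_iX_j$ is
$$\ll X_n^\epsilon\prod_{(i,j)\ \mathrm{free}}X_iX_j.$$
\end{prop}

Let $P$ be bad and in the cusp. Fix $\nu$ with $t_1\leq Y^{-\eta}$, take the basis of Lemma \ref{reduced}, and let $\sigma$ be the type of $B$. Write $t_i=Y^{\tau_i}$, and put
$$y_{ij}=1+\tau_i+\tau_j,\qquad g_k=\tau_{k+1}-\tau_k,\qquad m_k=1-g_k=y_{k,n-k}.$$
Then $m_k=m_{n-k}$, and
\begin{equation}\label{msum}
m:=m_1+\dots+m_{n-1}=n-1+2\tau_1\leq n-1-2\eta.
\end{equation}
The block $B_{[i],[\sigma(i)]}$ contains a nonzero integer. With (\ref{box}) and Lemma \ref{reduced}(b), we obtain
\begin{gather}
y_{i\sigma(i)}\geq0\quad\text{for all }i,\label{pivot}\\
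g_k>0\ \Longrightarrow\ \sigma(i)\leq n-k\ \text{ for some }i\leq k.\label{cut}
\end{gather}
It follows that $0\leq m_k\leq1$. In particular, there are $O(\log^nT)$ possibilities for $(\nu,t,\sigma)$.

Fix one of them. The bases in (\ref{box}) number at least $\prod_{i<j}t_j/t_i$, and all give matrices $B$ of type $\sigma$. They give distinct pairs $(A,B)$. Indeed, a change of basis preserving both matrices commutes with $\theta$ and fixes $e_1$, so it is the identity.

By (\ref{box}), the number of possible $A$ is $\ll\prod_{i\leq j,\ i+j>n+1}t_it_j$. Since $t_it_{n+1-i}=1$, the quotient of this product by $\prod_{i<j}t_j/t_i$ is $\prod_{i<j,\ i+j\leq n}t_it_j$. Apply Proposition \ref{cell} with $X_i=Y^{1/2}t_i$. The number of $P$ with the given $(\nu,t,\sigma)$ is then $O(Y^{N-s+\epsilon})$, where
$$N-s=\sum_{(i,j)\ \mathrm{free}}y_{ij}+\sum_{i\leq j,\ i+j<n}(\tau_i+\tau_{j+1}).$$
So Proposition \ref{cuspcount} follows if we show that, for large $T$,
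\begin{equation}\label{goal}
s\geq\eta/n.
\end{equation}

\subsection{The exponent $s$ as a sum of nonnegative terms}

The sum of $y_{ij}$ over all pairs is $N+n$, and $\sum_iy_{i\sigma(i)}=n$. Therefore
$$s=\sum_{(i,j)\in Z}y_{ij}-\sum_{i<\sigma(i)}y_{i\sigma(i)}-\sum_{i\leq j,\ i+j<n}(\tau_i+\tau_{j+1}).$$
Call $i$ an \emph{opener} if $i<\sigma(i)$, that is, if $(i,i)\in Z$. For the pairs of $Z$ with $i<j$, substitute $y_{ij}=m_j+\tau_i+\tau_{j+1}$. For the openers, substitute $y_{ii}-y_{i\sigma(i)}=(\tau_i+\tau_{i+1})-(\tau_{i+1}+\tau_{\sigma(i)})$. This gives
$$s=\sum_i\rho_i+\Lambda(\tau),\qquad\rho_i=\sum_{j>i,\ (i,j)\in Z}m_j\geq0,$$
where $\Lambda$ is the linear form
\begin{equation}\label{Lambda}
\Lambda(\tau)=\sum_{\substack{(i,j)\notin Z\\ i+j<n}}(-\tau_i-\tau_{j+1})+\sum_{\substack{(i,j)\in Z\\ i+j\geq n}}(\tau_i+\tau_{j+1})-\sum_{i<\sigma(i)}(\tau_{i+1}+\tau_{\sigma(i)}).
\end{equation}

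For $k<n/2$, let $\omega_k$ be the vector whose first $k$ coordinates are $-1$, whose last $k$ are $1$, and whose others are $0$. For $k=n/2$, use $\mp1/2$ in place of $\mp1$. Then $\tau=\sum_{k\leq n/2}g_k\omega_k$. With $\Lambda_k=\Lambda(\omega_k)$, we get
\begin{equation}\label{sk}
s\geq\sum_{k\leq n/2}s_k,\qquad s_k=\rho_k+g_k\Lambda_k.
\end{equation}
Let $F_k$ be the number of pairs $(i,j)\notin Z$ with $i\leq k$ and $j<n-k$. Let $G_k$ be the number of $j>n-k$ with $\sigma(j)\geq j$.

\begin{lem}\label{coeff}
If $k<n/2$, then $\Lambda_k\geq F_k+G_k-1$. If $k=n/2$, then $\Lambda_k\geq\rank B_k-1$, and also $\Lambda_k\geq k-2$ when $\sigma(1)=1$.
\end{lem}
\begin{proof}
At $\tau=\omega_k$, all terms of the first two sums in (\ref{Lambda}) are nonnegative.

Let $k<n/2$. Let $a$ be the number of openers $<k$, and $b$ the number of openers $\geq n-k$. A pair counted by $F_k$ contributes $1$ to the first sum, or $2$ if $j<k$. The $k-1-a$ diagonal pairs $(i,i)\notin Z$ with $i<k$ are of the latter kind. So the first sum is at least $F_k+k-1-a$. Diagonal pairs show that the second sum is at least $b$. In the third, the $\tau_{i+1}$ add up to $b-a$, and the $\tau_{\sigma(i)}$ to at most $k-G_k$. This gives the first bound.

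Let $k=n/2$. The first sum is $F_k$, and the second is at least the number of openers $>k$. In the third, an opener $i$ contributes $1$ if $i\geq k$, contributes $-1$ if $\sigma(i)\leq k$, and contributes $0$ otherwise. Hence
$$\Lambda_k\geq F_k+|\{i:i<\sigma(i)\leq k\}|-\mathbf1_{\sigma(k)>k}.$$
Since $F_k\geq|\{i<k:\sigma(i)\leq i\}|$, the right side is at least $|\{i\leq k:\sigma(i)\leq k\}|-1=\rank B_k-1$. If $\sigma(1)=1$, no pair $(1,j)$ is in $Z$, so $F_k\geq k-1$.
\end{proof}

In particular $\Lambda_1\geq-1$, so
\begin{equation}\label{s1}
s_1\geq m_1+\rho_1-1.
\end{equation}
Note also that if $k<n/2$ and $F_k=0$, then
\begin{equation}\label{Fzero}
\sigma([k])\subset\{n-k,\dots,n\},\qquad\rho_k\geq\sum_{k<j<n-k}m_j.
\end{equation}

\begin{lem}\label{nonneg}
We have $s_k\geq0$ for all $k\leq n/2$.
\end{lem}
\begin{proof}
We may assume $g_k>0$ and $\Lambda_k<0$. By (\ref{cut}) and Lemma \ref{coeff}, we then have $k<n/2$, $F_k=G_k=0$ and $\Lambda_k\geq-1$. It suffices to prove $\rho_k\geq1$.

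By (\ref{cut}) and (\ref{Fzero}), the set $\sigma([k])$ is $\{n-k,\dots,n\}$ with one element $j_0>n-k$ removed. Put $j=\sigma(j_0)$. Then $j\neq j_0$ since $G_k=0$, and $j$ lies neither in $[k]$ nor in $\sigma([k])$. So $k<j<n-k$.

If $g_j=0$, then $\rho_k\geq m_j=1$. Otherwise, (\ref{cut}) gives $i\leq j$ with $\sigma(i)\leq n-j<n-k$. This forces $k<i<j$. By (\ref{pivot}),
$$0\leq y_{i\sigma(i)}\leq y_{j-1,n-j}=m_{j-1}+m_j-1\leq\rho_k-1.\qedhere$$
\end{proof}

\subsection{An obstruction coming from the large prime}

So far the argument applies equally to the lattice $R$, which exists for every $P$. To prove (\ref{goal}) we have to use $p$. Put
$$h(x)=\det\,(xA-B)_{n-1},\qquad H(U)=\max_{|x|=Y}|U(x)|\quad(U\in\Z[x]).$$
By (\ref{box}), the $(i,j)$ entry of $xA-B$ has $H\ll Y^{y_{ij}}$. Hence $H(h)\ll Y^m$.

\begin{lem}\label{obstruction}
For large $T$, there is no factorization $h=x^jU^2V$ in $\Z[x]$ in which $H(U)\ll Y^{3/2-\eta}$, and either $H(V)\ll Y^{10/9}$ or $V$ is a constant of size $O(Y^2)$.
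\end{lem}
\begin{proof}
Let $z\in L$ be the last vector of the basis dual to $(e_i)$ for $\langle\,,\rangle_\nu$. The $(n,n)$ entry of $(xA-B)^{-1}$ is
$$\pm\frac{h(x)}{P(x)}=\big\langle(x-\theta)^{-1}z,z\big\rangle_\nu=\Tr\frac{\theta^\nu z^2}{P'(\theta)(x-\theta)}.$$
Comparing residues gives $h(\theta)=\pm\theta^\nu z^2\neq0$.

Suppose that $h=x^jU^2V$ as in the statement. Then the norm of $V(\theta)$ is a square up to sign. If $H(V)\ll Y^{10/9}$, Cauchy's inequalities give $V=ax-b$ with $|a|\leq T^{1/8}$ and $|b|\leq T^{9/8}$, so $ab=0$ by Lemma \ref{generic}(iii). In both cases, therefore,
$$z^2=c\,\theta^{j'}U(\theta)^2$$
with integers $j'$ and $0<|c|\ll Y^2$. By (ii), $j'$ is even. By (i), $c=c_0^2$ for an integer $c_0$. Thus
$$z=\pm c_0\theta^{j'/2}U(\theta)\in R\cap L=\mathfrak p.$$
Since $p>T^{3-\eta}$, we have $p\nmid c_0$, and so $p\mid U(r)$.

The bound on $H(U)$ gives $U=a'x-b'$ with $|a'|,|b'|<p$. As $U\neq0$, we get $a'\neq0$ and $b'/a'\equiv r\bmod p$. By (\ref{bad}), $p^2$ divides the nonzero integer $a'^nP(b'/a')$. Up to sign, this integer is the norm of $U(\theta)$, which is at most $H(U)^n$ in absolute value. Hence
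$$T^{2(n-1-\eta)}\ll T^{n(3/2-\eta)}.$$
This fails for large $T$, since the difference of the exponents is $(n-4)/2+(n-2)\eta>0$.
\end{proof}

\subsection{Proof of (\ref{goal})}

By (\ref{sk}) and Lemma \ref{nonneg}, it suffices to find one $s_k\geq\eta/n$. Note that $\eta/n<1/18$. Since $\tau_1\leq-\eta$, there is $k\leq n/2$ with $g_k\geq\eta/n$. For this $k$ we have $A_{[k],[n-k]}=0$. If $\Lambda_k\geq1$, we are done. Otherwise, Lemma \ref{coeff} and (\ref{cut}) leave three cases.

\medskip
\noindent\underline{First case:} $k<n/2$ and $F_k=0$. By (\ref{Fzero}), the block $[k]\times[n-k-1]$ of $xA-B$ vanishes. So $h=\pm U^2V$, where $U$ is the minor with rows $[k]$ and columns $n-k,\dots,n-1$, and $V$ is the principal minor on the indices $k<j<n-k$ (equal to $1$ if there are none). All the pairs $(1,j)$ with $j\leq k$ lie in $Z$, so
$$H(U)\ll Y^{m_1+\dots+m_k}\leq Y^{m_1+\rho_1},\qquad H(V)\ll Y^{\rho_k}.$$
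By Lemma \ref{obstruction}, either $m_1+\rho_1>10/9$ or $\rho_k>10/9$. In the first event $s_1>1/9$, by (\ref{s1}). In the second, $s_k\geq\rho_k-1>1/9$.

\medskip
\noindent\underline{Second case:} $k<n/2$, $F_k=1$ and $G_k=0$. Then $\sigma(n)\neq n$, so $B_{n-1}$ is singular. Thus $h=xV$ with $H(V)\ll Y^{m-1}$, and Lemma \ref{obstruction} gives $m>2+1/9$.

The region $i\leq k$, $j<n-k$ contains a pair outside $Z$, hence it contains a pivot $(a,b)$. The pairs $(a,n-k-1)$ and $(\min(k,b),b)$ are also in this region and outside $Z$. As $F_k=1$, the only such pair is the pivot $(k,n-k-1)$.

If $k\geq2$, then $m_1+\rho_1\geq m_1+\dots+m_{n-k-1}\geq m/2$, because $m_j=m_{n-j}$. So $s_1>1/18$, by (\ref{s1}).

If $k=1$ and $n\geq5$, then $\Lambda_1\geq0$, and $m_{n-2}=m_2$ gives
$$s_1\geq\rho_1\geq m_2+\dots+m_{n-3}\geq(m-2)/2>1/18.$$

If $k=1$ and $n=4$, then $\sigma(1)=2$. The first row and column of $(xA-B)_3$ are constant, and their common entry is zero. So $\deg h\leq1$, and $V$ is a constant of size $O(Y^{m-1})=O(Y^2)$. This contradicts Lemma \ref{obstruction}.

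\medskip
\noindent\underline{Third case:} $k=n/2$ and $\rank B_k=1$. Here $A_k=0$. An integral change of the first $k$ basis vectors turns $(xA-B)_k$ into $\mathrm{diag}(0,\dots,0,c)$, and does not change $h$. The integer $|c|$ is the gcd of the entries of $B_k$, so $0<|c|\leq Y$. The matrix defining $h$ has size $2k-1$, so $h=\pm cU^2$ for a minor $U$ of size $k-1$, and $H(U)\ll Y^{m/2}$.

Lemma \ref{obstruction} gives $m>3-2\eta$. By (\ref{msum}), $n>4$, so $k\geq3$. Since $\Lambda_k<1$, Lemma \ref{coeff} shows that $\sigma(1)\neq1$. As $B_k$ has rank $1$, it follows that $\sigma(1)>k$. Thus $(1,j)\in Z$ for all $j\leq k$, and (\ref{s1}) gives
$$s_1\geq m_1+\dots+m_k-1\geq m/2-1>1/2-\eta.$$

\medskip
This proves (\ref{goal}), and with it Proposition \ref{cuspcount} and Theorem \ref{tail}. \qed

\section{Proof of the corollaries}\label{corollaries}

The asymptotic of Corollary \ref{squarefree} is (\ref{TV}) for the event $d_\gamma=1$. A generator of the norm one subgroup of $\F_{p^n}^\times$ has order greater than $p^{n-1}$, so it has degree $n$ over $\F_p$. It defines an element of $\SL(n,\F_p)$ with $\Delta\neq0$. Hence every factor $\mu_p(p^2\nmid\Delta)$ is positive, and so is their product, by (\ref{psquare}). It follows also that $q_{1,1}>0$.

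For Corollary \ref{maximal}, note that $\chi_\gamma$ is irreducible with probability $1-O(T^{-\delta})$, by Lemma \ref{generic}, Proposition \ref{pullback} and (\ref{tight}). It remains to compute $\mu_p(E_{p,0,0})$. If $\Delta\neq0$ and $\Z_p[\gamma]$ is maximal, then $\Z_p^n$ is free of rank one over it, so $\gamma$ is cyclic. Let $P$ be a lift of $\bar P$ of the form (\ref{poly}). The other lifts are $P+pxQ$, with $\deg Q\leq n-2$. By Dedekind's criterion, maximality excludes exactly one class of $Q$ modulo $(p,\phi)$ for each repeated factor $\phi$ of $\bar P$. These conditions are independent, since the degrees of these $\phi$ add up to at most $n/2\leq n-1$. So a proportion $\prod_{\phi^2\mid\bar P}(1-p^{-\deg\phi})$ of the lifts give maximal orders, and Lemma \ref{density} yields the formula.

For Corollary \ref{class}, we always have $|\Delta|\ll T^{2N}$. Let $0<\eta<1$ be arbitrary. If $|\Delta(P)|\leq T^{2N-\eta}$, then $a_{n-1}$ is within $T^{n-1-\eta/n}$ of one of $n$ complex numbers determined by $a_1,\dots,a_{n-2}$. Such $P$ form a sparse set. By Proposition \ref{pullback}, $\log|\Delta|/\log T\to2N$ in probability. By Theorem \ref{main}, the ratio $\Delta/\Delta_\K=(u_\gamma f_\gamma)^2$ is bounded in probability, which gives the first limit. The second follows from the Brauer--Siegel theorem, by which $\log(h_\K R_\K)\sim\frac12\log|\Delta_\K|$ among fields of fixed degree. \qed

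\appendix
\section{Counting symmetric matrices in a Bruhat cell}\label{app}

\subsection{Two averages}

Let $M$ be a nonsingular symmetric integer matrix of size $d\leq n$, and let $G=\Z^d/M\Z^d$. The class of $Q(v)={}^tvM^{-1}v$ in $\Q/\Z$ depends only on the class of $v$ in $G$. For nonzero $y\in\Q/\Z$, let $\Phi(y)$ be the inverse of the distance from $y$ to $\Z$, and put $\Phi(0)=0$.

\begin{lem}\label{averages}
The following functions of $v\in G$ have mean $O(|G|^\epsilon)$:
\begin{itemize}
\item[(a)] $\Phi(\varphi(v))$, where $\varphi$ is $Q$ or a homomorphism $G\to\Q/\Z$;
\item[(b)] $\ord(v)\,\mathbf1_{Q(v)\in\Z}$, where $\ord(v)$ is the order of $v$ in $G$.
\end{itemize}
\end{lem}
\begin{proof}
(a) The values of $\varphi$ are reduced fractions $a/c$ with $c$ dividing $|G|$. Multiplication by integers prime to $|G|$ shows that all the values $t^2a/c$, $t\in(\Z/c\Z)^\times$, are taken equally often. So $a/c$ has probability $O(c^{-1+\epsilon})$. Since $\sum_a\Phi(a/c)\ll c\log(2c)$, the divisor bound concludes.

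(b) The mean is the product, over the primes $\ell$ dividing $|G|$, of
$$\int_{\Z_\ell^d}\max(1,|M^{-1}v|_\ell)\,\mathbf1_{Q(v)\in\Z_\ell}\,dv.$$
If $|M^{-1}v|_\ell=\ell^e$ with $e\geq1$, then $e\leq v_\ell(|G|)$, and $|\partial Q/\partial v_i|_\ell\geq\ell^e/2$ for some $i$. Fix the other coordinates. Then $Q$ is a nonconstant polynomial of degree at most $2$ in $v_i$, so it is at most two-to-one. By change of variables, the $v_i$ satisfying this derivative bound and $Q\in\Z_\ell$ have measure at most $4\ell^{-e}$. The integral is thus at most $1+4n\,v_\ell(|G|)$, and the product of these numbers is $O(|G|^\epsilon)$.
\end{proof}

\subsection{Proof of Proposition \ref{cell}}

We may assume that at least one matrix is counted. Then $X_iX_{\sigma(i)}\geq1$ for all $i$, as in (\ref{pivot}). So $X_iX_j\geq1$ for every free pair.

Put $I_k=\{i\leq k:\sigma(i)\leq k\}$. By the definition of $\sigma$, these are the indices of the rows of $B_k$ that are not combinations of earlier rows. They form a basis of the row space, so by symmetry $B_{I_k,I_k}$ is nonsingular. Define the weight
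$$w_k=\big[\Z^{I_k}:B_{I_k,[k]}\Z^k\big].$$
It depends only on $B_k$, and $w_0=w_n=1$. We claim that, given $B_{k-1}$,
\begin{equation}\label{step}
\sum_{B_k}\frac1{w_k}\ll\frac{X_n^\epsilon}{w_{k-1}}\prod_{i:\ (i,k)\ \mathrm{free}}X_iX_k,
\end{equation}
where the sum runs over the extensions of $B_{k-1}$ that occur in the matrices counted. Applying this for $k=n,\dots,1$ proves the proposition.

Write $I=I_{k-1}$, $M=B_{I,I}$, $G=\Z^I/M\Z^I$ and $v=B_{I,k}$. The vector $v$ lies in the box $|v_i|\leq X_iX_k$, and so do the columns of $M$. Translate the parallelepiped spanned by these columns to the points of the box lying in a given class of $G$. The translates have disjoint interiors and lie in a bounded dilate of the box. So each class contains
\begin{equation}\label{classes}
\ll\frac1{|G|}\prod_{i\in I}X_iX_k
\end{equation}
possible vectors $v$. Note also that $|G|\ll X_n^{2n}$.

Since $B_{k-1}$ has rank $|I|$, the Schur complement of $M$ in $B_k$ vanishes outside its last row and column. The entries of that column are
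$$z_i=B_{ik}-B_{i,I}M^{-1}v,\qquad i\in[k]\setminus I.$$
The least $i$ with $z_i\neq0$ is the index of the first row of $B_k$ outside the span of the rows $I$, so it is $\min(I_k\setminus I)$. This equals $\sigma(k)$ if $\sigma(k)\leq k$, and does not exist otherwise. Thus $v$ determines $B_{ik}$ for all $i\in[k]\setminus I$ with $i<\sigma(k)$. The free pairs $(i,k)$ are those with $i\in I$ or $\sigma(k)<i\leq k$.

\medskip
\noindent\underline{First case:} $\sigma(k)>k$. Then $v$ determines $B_k$, and $Q(v)=B_{kk}\in\Z$. Moreover $I_k=I$, and the lattice defining $w_k$ is obtained from the one defining $w_{k-1}$ by adjoining $v$. So $w_k\geq w_{k-1}/\ord(v)$. Now (\ref{step}) follows from (\ref{classes}) and Lemma \ref{averages}(b).

\medskip
\noindent\underline{Second case:} $j=\sigma(k)\leq k$. Projection to $\Z^{I\cup\{j\}}$ shows that $w_k$ is at least the covolume of the lattice spanned by the columns of $B_{I\cup\{j\},[k]}$. Subtract from row $j$ the combination $B_{j,I}M^{-1}$ of the rows $I$. This preserves the covolume, and turns row $j$ into $(0,\dots,0,z_j)$. Hence
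$$w_k\geq w_{k-1}|z_j|,\qquad z_j=B_{jk}-\varphi(v)\neq0,$$
where $\varphi(v)=B_{j,I}M^{-1}v$. Modulo $\Z$, the function $\varphi$ is $Q$ if $j=k$, and is a homomorphism on $G$ if $j<k$.

For fixed $v$, the sum of $1/|z_j|$ over the values of $B_{jk}$ is $O(\log X_n+\Phi(\varphi(v)))$. Each remaining entry $B_{ik}$, with $i\notin I$ and $j<i\leq k$, is free and takes at most $3X_iX_k$ values. Now (\ref{step}) follows from (\ref{classes}) and Lemma \ref{averages}(a). \qed

\end{document}
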